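# Pullbacks of arbitrary currents under rational maps with $\lambda_1^2>\lambda_2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a dominant rational self-map of a projective manifold with $\lambda_1^2>\lambda_2$. Without assuming algebraic stability, we determine the asymptotics of $(f^n)^*S$ for every positive closed $(1,1)$-current $S$. The normalized pullbacks converge to a periodic cycle in a fixed finite-dimensional simplicial cone, and the coefficients are given by the values of finitely many eigenvaluations on $S$. This extends a theorem of Coman and Guedj on a special class of polynomial automorphisms.

## 1. Introduction

Let $X$ be a complex projective manifold of dimension $k\ge2$, $H$ a very ample divisor, and $\omega\in c_1(H)$ a Kähler form. The degree of a closed $(1,1)$-current is $\deg S=\int S\wedge\omega^{k-1}$. Let $f:X\dashrightarrow X$ be a dominant rational map, with first two dynamical degrees $\lambda=\lambda_1$ and $\lambda_2$. One always has $1\le\lambda_2\le\lambda_1^2$. Put $d_n=\deg (f^n)^*\omega$.

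### Known results

Coman and Guedj [CG, Theorem 1] consider a polynomial automorphism of $\mathbb C^k$ satisfying three hypotheses:

* the hyperplane at infinity $H_\infty$ is contracted to a point $X^+$ outside the indeterminacy set $I^+$;
* $\lambda_1>\lambda_2$;
* $I^+$ is attracting for $f^{-1}$.

For every positive closed $S$ of degree one they prove
$$\lambda^{-n}(f^n)^*S\to c_S[H_\infty]+(1-c_S)T_+ .$$
Here $T_+$ is the Green current, and $c_S$ is a generalized Lelong number, positive exactly when $\nu(S,X^+)>0$. Their Remark 2.3 notes that the convergence survives without the last two hypotheses, but with no interpretation of $c_S$.

For algebraically stable maps, pullbacks of smooth forms converge on $\mathbb P^k$ (Sibony [S]) and on surfaces with $\lambda_1^2>\lambda_2$ (Diller–Dujardin–Guedj [DDG]). Guedj [G1, G2] and Bayraktar [Ba] treat currents with zero Lelong numbers. More singular currents have been treated for special classes of maps:

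* stable birational maps [FG];
* regular automorphisms [DS, Theorem 8.1];
* certain polynomial maps of $\mathbb C^2$ [Pr], for which stable models come from [FJ2];
* holomorphic endomorphisms of $\mathbb P^k$ [FJ1, DS, Pa], which have $\lambda_2=\lambda_1^2$.

Without stability, the condition $\lambda_1^2>\lambda_2$ is known to control the *degrees* (Boucksom–Favre–Jonsson [BFJ1], Dang–Favre [DF]). Convergence of *currents* in the absence of a stable model was obtained by Diller and Roeder for a class of toric surface maps [DR].

### New results

Valuations on $\mathbb C(X)$ are real-valued and trivial on $\mathbb C^*$, and $f_*v(h)=v(h\circ f)$. Let $S=\alpha+dd^cu$, with $\alpha$ smooth and $u$ quasi-plurisubharmonic (qpsh). Following [BFJ2], put
$$v(S)=v(u)=\lim_{p\to\infty}\tfrac1p\,v(\mathcal J(pu)),$$
where $\mathcal J$ denotes the multiplier ideal. For $v=\operatorname{ord}_x$ this is the Lelong number at $x$. We will show that the limit exists for the valuations below.

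**Theorem A.** *Assume $\lambda_1^2>\lambda_2$. There exist an integer $r\ge0$, linearly independent positive closed $(1,1)$-currents $T,T_1,\dots,T_r$ of degree one, nontrivial valuations $v_1,\dots,v_r$, and a permutation $\sigma$ with $f_*v_i=\lambda v_{\sigma(i)}$, such that the following holds for every positive closed $(1,1)$-current $S$ on $X$.*

1. *The limit $a(S)=\lim d_n^{-1}\deg (f^n)^*S$ exists, and $\sum_i v_i(S)\le a(S)$.*
2. *In the weak sense of currents,*
$$\frac{(f^n)^*S}{d_n}-\Big(a(S)-\sum_i v_i(S)\Big)T-\sum_i v_{\sigma^n(i)}(S)\,T_i\longrightarrow0 .$$
3. *$v_i(S)>0$ if and only if $S$ has positive generic Lelong number along the center $Z_i\subsetneq X$ of $v_i$.*

*In particular, $d_n^{-1}(f^n)^*S\to a(S)T$ if and only if the generic Lelong numbers of $S$ along $Z_1,\dots,Z_r$ all vanish.*

The map need not be polynomial, invertible or algebraically stable. To my knowledge, the theorem is new already for $X=\mathbb P^2$ and $S=\omega$.

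**Corollary B.** *Let $f$ be a polynomial automorphism of $\mathbb C^k$ with $\lambda_1^2>\lambda_2$. There is a valuation $v$ with $f_*v=\lambda v$ such that, for every positive closed $S$ of degree one on $\mathbb P^k$,*
$$\frac{(f^n)^*S}{\deg f^n}\longrightarrow v(S)[H_\infty]+(1-v(S))T,\qquad 0\le v(S)\le1 .$$
*If $f$ is algebraically stable, then $T=T_+$, and $v(S)>0$ if and only if $S$ has positive generic Lelong number along $X^+$. Here $X^+$ is the image of $H_\infty$ under $f^n$ for large $n$, and it need not be a point or avoid $I^+$.*

The first hypothesis of [CG] alone implies stability and $\lambda_1^2>\lambda_2$ (see §8). So Corollary B contains their convergence theorem, and $v(S)$ equals their Lelong number whenever their theorem applies. It also supplies the interpretation missing in their Remark 2.3.

For unstable automorphisms I do not exclude the degenerate case where $v$ is trivial and $T=[H_\infty]$. The convergence holds in that case too. The hypothesis $\lambda_1^2>\lambda_2$ cannot be dropped, even for regular automorphisms (§8).

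### Method

To almost every orbit we attach a two-sided orbit of valuations, which records the rate at which functions become small along it. The inequality $\lambda_1^2>\lambda_2$ forces these valuations to lie on finitely many periodic rays.

Several ideas come from elsewhere. Volume estimates and Demailly approximation were used for equidistribution in [G1, G2, Pa]. The function space of §4 is Dinh and Sibony's space of d.s.h. functions. Lemma 1 is a form of the spectral gap of [BFJ1, DF], proved here with Siu's inequality in the spirit of Xie [X]. Lemma 5 is suggested by Ben Yaacov and Hrushovski's description of positive functionals on divisors as measures on valuations.

## 2. Conventions and quoted results

Until the final example we assume $\lambda^2>\lambda_2$, so that $\lambda>1$. Let $\mu$ be the probability measure proportional to $\omega^k$. We normalize $dd^c\log|h|=[\operatorname{div}h]$ and give $\mathcal O(H)$ a metric of curvature $\omega$.

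**Models.** A *model* is a projective manifold with a birational morphism to $X$. Functions, forms, classes, divisors and currents on a model are identified with their pullbacks to higher models. All currents are differences of positive closed $(1,1)$-currents, and are pulled back through local potentials.

If $R$ lives on a model $Y$, then from now on $f^*R$ is its pullback to a model on which $f$ lifts to a morphism into $Y$. With this convention, $(f^n)^*=(f^*)^n$ always holds. We write $R_X$ for the pushforward to $X$, and $\deg R=\deg R_X$. The usual pullback, used in §1, is $((f^n)^*S)_X$. Put
$$L=\lambda^{-1}f^* .$$

For real $(1,1)$-classes, $\alpha\preceq\beta$ means that $\beta-\alpha$ contains a positive current. This order is preserved by $f^*$ and by $\deg$. By definition, $\lambda_j=\lim\big((f^{n*}H)^j\cdot H^{k-j}\big)^{1/n}$.

**Valuations.** A valuation is evaluated on divisors and ideal sheaves using local equations at its center. Put $f_\bullet v=\lambda^{-1}f_*v$, so that $f_\bullet v(D)=v(LD)$. Since $\mathbb C(X)$ is finite over $f^*\mathbb C(X)$, the valuation $f_\bullet v$ is trivial if and only if $v$ is.

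Principalizing $\mathcal O(-D)+\mathcal O(-D')$ gives a divisor $\min(D,D')$ on a higher model. Every valuation $v$ takes the value $\min(v(D),v(D'))$ on it. The maximum is defined similarly.

We use the following standard results.

**(Q1)** If $P,Q$ are nef real $(1,1)$-classes and $P^k>kP^{k-1}Q$, then $Q\preceq P$ (Siu [La, Theorem 2.2.15]; Popovici [Po] for transcendental classes). The sequence $j\mapsto P^jQ^{k-j}$ is log-concave (Khovanskii–Teissier).

**(Q2)** For a nonzero ideal sheaf $\mathfrak a$, let $u_{\mathfrak a}=\log\max\|s_j\|$, where the $s_j$ generate some $\mathfrak a\otimes\mathcal O(qH)$. For $u$ qpsh, $\mathcal J(u)$ is the coherent ideal of germs $h$ with $|h|^2e^{-2u}$ locally integrable. Then
$$e^{2(u_{\mathcal J(u)}-u)}\in L^1(\mu),\qquad u\le u_{\mathcal J(u)}+O(1),$$
the latter by the Ohsawa–Takegoshi theorem. By Skoda's theorem, $\mathcal J(u)_x$ is trivial if $\nu(u,x)<1$ and nontrivial if $\nu(u,x)\ge k$. In particular, there is $c_0>0$ such that $\mathcal J(c_0u)=\mathcal O_X$ for all $\omega$-psh $u$. See [De].

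**(Q3)** For a smooth closed real $(1,1)$-form $\beta$ on a model $Y$, the $\beta$-psh functions with supremum $0$ form a compact subset of $L^1(Y)$. A $\beta$-psh function on a higher model descends to $Y$.

**(Q4)** (Weak approximation.) Let $w_1,\dots,w_s$ be pairwise nonproportional nontrivial valuations. For each $i$ there is $h\in\mathbb C(X)^*$ with $w_i(h)>0$ and $w_j(h)=0$ for $j\ne i$. In particular the $w_i$ are linearly independent.

## 3. Cohomology classes

Fix $\rho$ with $\sqrt{\lambda_2}/\lambda<\rho<1$.

**Lemma 1.**

(a) *$d_n/\lambda^n$ converges to some $\kappa\in(0,\infty)$. For every class $\alpha$ on a model, $a(\alpha)=\lim d_n^{-1}\deg f^{n*}\alpha$ exists. The functional $a$ is linear and monotone, with $a(H)=1$ and $a\circ L=a$.*

(b) *There is $C_0$ such that $L^nH\preceq C_0H$ for all $n\ge0$.*

(c) *If $a(\alpha)=0$, then $\pm L^n\alpha\preceq C_\alpha\rho^nH$ for all $n\geq0$.*

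*Proof.* Put $\theta_n=f^{n*}H/d_n$, $\alpha_n=f^{n*}\alpha/d_n$ and $a_n=\deg\alpha_n$. We first show that, for some $K=K(\alpha)$,
$$\pm(\alpha_n-a_n\theta_n)\preceq K\rho^nH. \tag{1}$$
By linearity we may assume that $\alpha$ is Kähler on its model. Then $c^{-1}H\preceq\alpha\preceq cH$ for some $c$, so $c^{-1}\le a_n\le c$.

The class $M=\alpha_n+a_n\theta_n$ is nef and big, and $M\preceq2c\theta_n$. The numbers $m_j=M^jH^{k-j}$ satisfy $m_1=2a_n$ and
$$m_2\le4c^2\theta_n^2H^{k-2}\le C\rho^{2n}.$$
By log-concavity, $m_j\le m_1(m_2/m_1)^{j-1}\le C\rho^{nj}$ for $2\le j\le k$.

Let $P,Q$ be $\alpha_n,a_n\theta_n$ in either order, and let $\varepsilon=K\rho^n$ with $K\ge1$. Since $\deg P=\deg Q$, the terms in $\varepsilon^{k-1}$ cancel in the following expansion:
$$(P+\varepsilon H)^k-k(P+\varepsilon H)^{k-1}Q\ \ge\ \varepsilon^kH^k-C\sum_{j=2}^k\varepsilon^{k-j}m_j\ \ge\ \varepsilon^k\big(H^k-C'K^{-2}\big).$$
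For large $K$ this is positive, and (Q1) gives (1).

Now let $\alpha$ be arbitrary. Applying $f^*$ to (1) and taking degrees gives
$$\frac{d_{n+1}}{d_n}\,|a_{n+1}-a_n|\le Kd_1\rho^n.$$
Since $f^*H$ is big, $d_{n+1}/d_n$ is bounded below by a positive constant. Hence $a_n=a(\alpha)+O(\rho^n)$.

For $\alpha=f^*H$ we have $a_n=d_{n+1}/d_n$, whose limit must be $\lambda$. Thus $d_{n+1}/d_n=\lambda+O(\rho^n)$, and (a) follows.

By (Q1), $\theta_n\preceq tH$ whenever $tH^k>k$. This gives (b). Part (c) follows from (1), (b) and $a_n=O(\rho^n)$. ∎

## 4. Functions and smooth forms

Let $\mathcal D\subset L^1(\mu)$ be the space of differences of qpsh functions. Put
$$|\varphi|_*=\inf\{t>0:\varphi=u-u'\text{ with }u,u'\ t\omega\text{-psh}\},\qquad\|\varphi\|=\|\varphi\|_{L^1}+|\varphi|_* .$$
By (Q3), we have $\|\varphi-\int\varphi\,d\mu\|\le C|\varphi|_*$, and closed balls of $\mathcal D$ are compact in $L^1$.

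We say that a current on $X$ is $O(t)$ if it is a difference of two positive closed currents of degree at most $Ct$. For fixed $C$, this condition passes to weak limits. If $\varphi\in L^1$ and $dd^c\varphi=O(t)$, then $|\varphi|_*\le C't$. Indeed, the two positive currents have the same class, and it has a smooth representative bounded above by $C't\omega$.

In particular, qpsh functions on models belong to $\mathcal D$, and each family in (Q3) is bounded in $\mathcal D$.

**Lemma 2.** *For $\varphi\in\mathcal D$ and $n\geq0$, we have $\|L^n\varphi\|\le\lambda^{-n}|\int\varphi\,d\mu|+C|\varphi|_*$.*

*Proof.* If $u$ is $\omega$-psh, then $dd^c(u\circ f^n)$ is a difference of two positive closed currents of degree $d_n$. Hence $|\varphi\circ f^n|_*\le C\lambda^n|\varphi|_*$.

Applying (Q3) to $\omega$ and to $f^*\omega$ gives $|\int(\varphi\circ f-\varphi)\,d\mu|\le C|\varphi|_*$. Apply this to $\varphi\circ f^j$ and sum over $j<n$ to get
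$$\Big|\int(\varphi\circ f^n-\varphi)\,d\mu\Big|\le C\lambda^n|\varphi|_* .$$
The lemma follows from these two bounds. ∎

The operator $L$ is $L^1$-continuous on bounded subsets of $\mathcal D$, because it preserves boundedness and convergence in measure. For a nonprincipal ultrafilter $U$ on $\mathbb N$ and $m\in\mathbb Z$, define
$$\Lambda_{U,m}\varphi=\lim_{n\to U}L^{n+m}\varphi\quad\text{in }L^1.$$
These operators are linear and order preserving, commute with maxima, and annihilate bounded functions. Moreover
$$\|\Lambda_{U,m}\varphi\|\le C|\varphi|_*,\qquad\Lambda_{U,m+1}=L\Lambda_{U,m}=\Lambda_{U,m}L. \tag{2}$$

**Proposition 3.** *There is a positive closed current $T$ of degree one such that $(L^n\alpha)_X\to\kappa\,a(\alpha)T$ for every smooth closed real $(1,1)$-form $\alpha$ on a model.*

*Proof.* **Step 1: the case $a(\alpha)=0$.** Fix $n$ and put $\varepsilon_n=C_\alpha\rho^n$. By Lemma 1(c), there are qpsh functions $\psi^\pm\le0$ on a model with
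$$R^\pm=\varepsilon_n\omega\pm L^n\alpha+dd^c\psi^\pm\ge0 .$$
The sum $\psi^++\psi^-$ is $2\varepsilon_n\omega$-psh. Both summands are nonpositive, so Lemma 2 gives $\limsup_j\|L^j\psi^+\|_{L^1}\le C\varepsilon_n$.

Also $\deg L^jR^+\le2\varepsilon_n\deg L^jH\le C\varepsilon_n$. Therefore
$$(L^{n+j}\alpha)_X=-dd^cL^j\psi^++O(\varepsilon_n).$$
Letting $j\to\infty$ and then $n\to\infty$ shows that $(L^j\alpha)_X\to0$.

**Step 2: the case $\alpha=\omega$.** Put $\tau_n=(L^n\omega)_X$. These currents are positive, and their degrees tend to $\kappa$. Step 1, applied to $L\omega-\omega$, gives $\tau_{n+1}-\tau_n\to0$. Hence $\tau_U=\lim_{n\to U}\tau_{n+i}$ does not depend on $i\in\mathbb Z$. We must show that $\tau_U=\tau_V$ for any two nonprincipal ultrafilters.

Apply Lemma 1(c) to $LH-H$ and sum. This gives $\pm(L^mH-L^nH)\preceq\varepsilon_nH$ for $m\ge n$, where now $\varepsilon_n=C\rho^n$. Choose a qpsh function $\psi_{n,m}$ on a model, with supremum $0$, such that
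$$R_{n,m}=L^n\omega+\varepsilon_n\omega-L^m\omega+dd^c\psi_{n,m}\ge0 .$$
The class of $R_{n,m}$ is $\preceq2\varepsilon_nH$. Applying $L^j$ gives, uniformly in $n,m,j$,
$$\tau_{m+j}-\tau_{n+j}=dd^cL^j\psi_{n,m}+O(\varepsilon_n).$$

Since $L^m\omega\ge0$, the function $\psi_{n,m}$ is $(L^n\omega+\varepsilon_n\omega)$-psh. By (Q3), for fixed $n$ these functions are bounded in $\mathcal D$. Let $\psi_{n,V}\le0$ be their limit as $m\to V$. In the last display, let $m\to V$, replace $j$ by $j+i$, and let $j\to U$. We obtain
$$\tau_V-\tau_U=dd^c\Lambda_{U,i}\psi_{n,V}+O(\varepsilon_n)\qquad(i\in\mathbb Z). \tag{3}$$

Add to (3) the same identity with $U$ and $V$ exchanged. The functions
$$\chi_i=\Lambda_{U,i}\psi_{n,V}+\Lambda_{V,i}\psi_{n,U}$$
then satisfy $|\chi_i|_*\le C\varepsilon_n$. By (2), they are bounded in $\mathcal D$ for fixed $n$, and $\chi_0=L^i\chi_{-i}$ for $i\ge0$. Letting $i\to\infty$ in Lemma 2 gives $\|\chi_0\|\le C\varepsilon_n$.

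Both summands of $\chi_0$ are nonpositive, so $\|\Lambda_{U,0}\psi_{n,V}\|_{L^1}\le C\varepsilon_n$. Letting $n\to\infty$ in (3) with $i=0$ gives $\tau_U=\tau_V$.

Define $T$ by $\kappa T=\lim\tau_n$. The general case follows by applying Step 1 to $\alpha-a(\alpha)\omega$. ∎

## 5. The valuations attached to an orbit

Choose a nonzero section $s_0$ of some $\mathcal O(qH)$ whose divisor $D_0$ dominates the ramification divisor of a lift of $f$ to a morphism $Y\to X$. After scaling $s_0$, the function $\ell=\log\|s_0\|$ satisfies $\ell\le0$ and
$$f^*\mu\ge e^{2\ell}\mu\quad\text{almost everywhere, as volume forms.} \tag{4}$$

For a valuation $v$, put
$$B(v)=\sup\{v(D)/p:\ p\ge1,\ D\in|pH|\}\in[0,\infty].$$
It vanishes only for the trivial valuation. Call a sequence of valuations $(w_m)_{m\in\mathbb Z}$ *admissible* if
$$w_{m+1}=f_\bullet w_m,\qquad c_0B(w_m)\le\sum_{i\ge1}\lambda^{-i}w_{m-i}(D_0),\qquad\liminf_{m\to-\infty}B(w_m)<\infty. \tag{5}$$

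**Proposition 4.** *Fix $U$. To almost every $z\in X$ one can attach an admissible sequence $(w_m^z)$ with the following properties.*

(a) *For every qpsh $u$, the limit defining $w_m^z(u)$ exists and is finite, and $w_m^z(u)\ge w_m^z(\mathcal J(u))$.*

(b) *The map $u\mapsto w_m^z(u)$ extends to a linear functional on $\mathcal D$. If $D$ is a divisor on a model, with canonical section $s_D$ and any smooth metric, then $w_m^z(\log\|s_D\|)=w_m^z(D)$.*

(c) *For each $\varphi\in\mathcal D$, we have $\Lambda_{U,m}\varphi(z)=-w_m^z(\varphi)$ for almost every $z$.*

*Proof.* Write $\Lambda_m=\Lambda_{U,m}$.

**Pointwise values.** Write $\kappa T=\beta+dd^cg$, with $\beta$ smooth and $g\le0$ qpsh. If $u$ is $t\omega$-psh, then $t\tau_n+dd^cL^nu\ge0$. Hence $\Lambda_mu+tg$ agrees almost everywhere with a $t\beta$-psh function.

At every point, a qpsh function is the limit of its averages over shrinking coordinate balls. So at every $z$ with $g(z)>-\infty$ we can define, simultaneously for all qpsh $u$,
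$$\gamma_m(u)=-\lim_{\epsilon\to0}\ \operatorname{avg}_{\mathbb B(z,\epsilon)}\Lambda_mu\ \in[0,\infty].$$
The functional $\gamma_m$ is additive, positively homogeneous and order reversing. It vanishes on bounded functions. It also satisfies $\gamma_m(\max(u,u'))=\min(\gamma_m(u),\gamma_m(u'))$, because a maximum of two $t\beta$-psh functions is $t\beta$-psh.

Put $A_m(z)=\sum_{i\ge1}\lambda^{-i}\gamma_{m-i}(\ell)$. By (2), $\int A_m\,d\mu\le C$ uniformly in $m$. By Fatou's lemma, almost every $z$ satisfies
$$g(z)>-\infty,\qquad A_m(z)<\infty\ \text{ for all }m,\qquad\liminf_{m\to-\infty}A_m(z)<\infty.$$
Fix such a point $z$.

**The volume inequality.** We claim that for every qpsh $u$,
$$\gamma_m(u_{\mathcal J(u)})\le\gamma_m(u)\le\gamma_m(u_{\mathcal J(u)})+A_m. \tag{6}$$
The first inequality follows from (Q2). For the second, put $h=u_{\mathcal J(u)}-u$ and
$$\Phi_n=L^nh+\sum_{i=1}^n\lambda^{-i}L^{n-i}\ell .$$
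Let $\delta$ be the topological degree of $f$. By (4) and the chain rule,
$$\int e^{2\lambda^n\Phi_n}\,d\mu\le\int (f^n)^*(e^{2h}\mu)=\delta^n\int e^{2h}\,d\mu ,$$
and the last integral is finite by (Q2). Thus $\mu\{\Phi_n>\epsilon\}\to0$ for every $\epsilon>0$. Taking the $L^1$ limit of $\Phi_{n+m}$ along $U$ gives
$$\Lambda_mu_{\mathcal J(u)}+\sum_{i\ge1}\lambda^{-i}\Lambda_{m-i}\ell\le\Lambda_mu\quad\text{almost everywhere.}$$

Represent each term of the series $\sum_i\lambda^{-i}(\Lambda_{m-i}\ell+qg)$ by a qpsh function. The partial sums decrease, are $C\omega$-psh for a fixed $C$, and are bounded in $L^1$. So the pointwise sum is qpsh, and the limit of its averages at $z$ can be computed term by term. Averaging the last inequality around $z$ proves (6).

Applying (6) to $c_0u$ gives
$$c_0\gamma_m(u)\le A_m\quad\text{for every }\omega\text{-psh }u. \tag{7}$$
So $\gamma_m$ is finite, and it extends linearly to $\mathcal D$ by the same limit of averages.

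**The valuations.** For nonzero sections $s,s'$ of $\mathcal O(pH)$, put
$$w_m(s/s')=\gamma_m(\log\|s\|)-\gamma_m(\log\|s'\|).$$
Additivity, the maximum rule and the inequality $\|s+s'\|\le2\max(\|s\|,\|s'\|)$ show that $w_m$ is a valuation.

The maximum rule, applied to a basis of sections of $\mathcal O(H)$, gives a section $x$ with $\gamma_m(\log\|x\|)=0$. The center of $w_m$ lies in the chart $\{x\neq0\}$, where $s/x^p$ is an equation of $\operatorname{div}s$. Hence $w_m(\operatorname{div}s)=\gamma_m(\log\|s\|)$, and $w_m(\mathfrak a)=\gamma_m(u_{\mathfrak a})$ for every nonzero ideal $\mathfrak a$.

Apply (6) to $pu$, divide by $p$, and let $p\to\infty$. This gives $w_m(u)=\gamma_m(u)$, which proves (a), (c) and the linearity in (b).

Every divisor $D$ on a model is the difference of the divisors defined by two ideals $\mathfrak a,\mathfrak b$ of $\mathcal O_X$. Then $\log\|s_D\|=u_{\mathfrak a}-u_{\mathfrak b}+O(1)$, which completes (b).

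Finally, (2) gives $w_{m+1}=f_\bullet w_m$, and (7) gives $c_0B(w_m)\le A_m$. By the choice of $z$, the sequence is admissible. ∎

## 6. Admissible sequences are periodic

Write $v\le ta$ if $v(D)\le t\,a(D)$ for all effective divisors $D$ on all models.

**Lemma 5.** *Let $w_1,\dots,w_s$ be pairwise nonproportional nontrivial valuations with $w_i\le a$. Then $\sum_iw_i(D)\le a(D)$ for every effective divisor $D$ on a model.*

*Proof.* We may assume $s\ge2$. By (Q4), choose rational functions $h_{ij}=h_{ji}^{-1}$ with $w_i(h_{ij})>0>w_j(h_{ij})$ for $i\ne j$. On a suitable model, put
$$E_i=\max\big(0,\min_{j\ne i}\operatorname{div}h_{ij}\big),\qquad D_i=\min(D,pE_i).$$
We have $w_i(E_i)>0$, so $w_i(D_i)=w_i(D)$ for large $p$.

No valuation is positive on two different $E_i$. So the effective divisors $D_i\le D$ have no common components, and $\sum D_i\le D$. Therefore
$$\sum w_i(D)=\sum w_i(D_i)\le\sum a(D_i)\le a(D).\qquad∎$$

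**Proposition 6.** *The nontrivial valuations occurring in admissible sequences lie on finitely many rays. There is $N\ge1$ such that each of them is fixed by $f_\bullet^N$. Each of them satisfies $w\le ta$ for some finite $t$.*

*Proof.* For an effective divisor $D$ on a model and $t>0$, we have
$$D\preceq tH\ \Longrightarrow\ v(D)\le tB(v). \tag{8}$$
Indeed, $t'H-D$ is big for every rational $t'>t$. So for suitable $p$, the divisor $pD$ is dominated by the pullback of a member of $|pt'H|$.

By (8) and Lemma 1(b),
$$B(f_\bullet^nv)\le C_0B(v)\qquad(n\ge0). \tag{9}$$

Let $(w_m)$ be a nontrivial admissible sequence. By (9) and the last condition in (5), $\sup_mB(w_m)$ is finite. Rescale the sequence so that this supremum is $1$, and choose $m_0$ with $B(w_{m_0})\ge1/2$. By (9),
$$(2C_0)^{-1}\le B(w_m)\le1\qquad(m\le m_0). \tag{10}$$
The second condition in (5) now shows that
$$w_m(D_0)\ge\eta:=\frac{c_0(\lambda-1)}{4C_0}\quad\text{for infinitely many }m<0. \tag{11}$$

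Let $D$ be an effective divisor on a model. Lemma 1(b), together with Lemma 1(c) applied to $D-a(D)H$, gives $L^nD\preceq(C_0a(D)+C_D\rho^n)H$. By (8),
$$w_m(D)=w_{m-n}(L^nD)\le C_0a(D)+C_D\rho^n .$$
Letting $n\to\infty$ shows that $w_m\le C_0a$ for all $m$.

Let $\mathcal R$ be the set of rays containing a valuation $w$ with $w\le C_0a$ and $w(D_0)\ge\eta$. This set does not depend on the sequence. By Lemma 5, it has at most $C_0a(D_0)/\eta$ elements.

By (11), some ray of $\mathcal R$ contains $w_m$ for infinitely many negative $m$. Some iterate $f_\bullet^p$ therefore acts on this ray as multiplication by a number $t>0$. Every term of the sequence is a forward image of a term on this ray, so $w_{m+p}=tw_m$ for all $m\in\mathbb Z$. By (10), $t=1$.

Thus the sequence is periodic and lies on the orbit of a periodic ray belonging to the finite set $\mathcal R$. Take for $N$ a common period of these rays. ∎

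## 7. Proof of Theorem A

**Step 1: convergence of $L^{nN}$ on $\mathcal D$.** Consider the nontrivial valuations $w_0^z$ of Proposition 4, as $U$ and $z$ vary. By Proposition 6, they lie on finitely many rays. Choose representatives $v_1,\dots,v_s$ of these rays. Each has properties (a) and (b) of Proposition 4.

By (Q4), choose $\varphi_i\in\mathcal D$ with $v_j(\varphi_i)=\delta_{ij}$, and put $G_i^U=-\Lambda_{U,0}\varphi_i$. For almost every $z$, the valuation $w_0^z$ is a nonnegative multiple of a single $v_i$. So Proposition 4(c) gives
$$\Lambda_{U,0}\varphi=-\sum_iv_i(\varphi)G_i^U,\qquad G_i^U\ge0,\qquad G_i^UG_j^U=0\quad(i\ne j). \tag{12}$$
Since $w_N^z=w_0^z$, we also have
$$L^N\Lambda_{U,0}=\Lambda_{U,N}=\Lambda_{U,0}. \tag{13}$$

Let $F=\ker(L^N-\mathrm{id})\subset\mathcal D$. Suppose $U$ contains the set of multiples of $N$. Then $\Lambda_{U,0}$ is the identity on $F$, so by (13) it is a projection onto $F$. By (12), its kernel is the intersection of the $\ker v_i$ over those $i$ with $G_i^U\ne0$. A projection is determined by its image and kernel, so only finitely many such operators $\Lambda_{U,0}$ occur.

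For each $\varphi\in\mathcal D$, the relatively compact sequence $(L^{nN}\varphi)_n$ therefore has finitely many cluster points in $L^1$. By (13), its consecutive differences tend to zero, so its cluster set is connected. Hence the sequence converges. Discarding the indices whose coefficient function is zero, we obtain
$$\Pi\varphi:=\lim_nL^{nN}\varphi=-\sum_{i=1}^rv_i(\varphi)G_i,$$
where $G_1,\dots,G_r\in F$ are linearly independent.

**Step 2: the permutation.** Apply $\Pi L=L\Pi$ to $\log|h|$, for $h\in\mathbb C(X)^*$. This gives
$$\sum_i(f_\bullet v_i)(h)\,G_i=\sum_iv_i(h)\,LG_i. \tag{14}$$
Hence $f_\bullet v_i$ lies in the span of $v_1,\dots,v_r$. By (Q4), it is proportional to some $v_{\sigma(i)}$. We have $\sigma^N=\mathrm{id}$.

Put $b(v)=\inf\{t:v\le ta\}$. By Proposition 6, $0<b(v_i)<\infty$. Rescale $v_i$ and $G_i$ so that $b(v_i)=1$. Since $a\circ L=a$, we have $b(f_\bullet v)\le b(v)$, and equality must hold along a periodic orbit. Therefore $f_\bullet v_i=v_{\sigma(i)}$.

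Now (14) gives $LG_{\sigma(i)}=G_i$. Considering each residue class of $n$ modulo $N$, we conclude that
$$L^n\varphi+\sum_iv_{\sigma^n(i)}(\varphi)G_i\longrightarrow0\quad\text{in }L^1,\text{ for every }\varphi\in\mathcal D. \tag{15}$$

**Step 3: the currents.** Put $T_i=T-\kappa^{-1}dd^cG_i$, which has degree one. Let $S=\alpha+dd^c\varphi$ be a positive closed current on any model, with $\alpha$ smooth. Proposition 3, (15) and $d_n\sim\kappa\lambda^n$ give
$$d_n^{-1}(f^{n*}S)_X-a(S)T-\sum_iv_{\sigma^n(i)}(\varphi)(T_i-T)\longrightarrow0. \tag{16}$$
For $S$ on $X$, this is assertion 2.

We next show that $T_i\ge0$. Since $b(v_i)=1$, for each $\epsilon>0$ there is a positive multiple $D$ of an effective divisor on a model with
$$v_i(D)=1\le a(D)\le1+\epsilon.$$
By Lemma 5, $\sum_{j\ne i}v_j(D)\le\epsilon$. Apply (16) to $[D]$ along multiples of $N$, using Proposition 4(b). The limit $a(D)T+\sum_jv_j(D)(T_j-T)$ is positive, and it tends to $T_i$ as $\epsilon\to0$.

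For linear independence, suppose $tT+\sum t_iT_i=0$. Taking degrees gives $t+\sum t_i=0$, so $\sum t_iG_i$ is constant. It is fixed by $L^N$, hence zero. Thus all the coefficients vanish.

**Step 4: assertions 1 and 3.** Let $S=\alpha+dd^cu$ be positive on $X$. The limit $a(S)$ exists by Lemma 1. For $p\ge1$, let $E_p$ be the effective divisor defined by $\mathcal J(pu)$ on a model. By (Q2), $pS-[E_p]\ge0$. Lemma 5 gives
$$\sum_iv_i(\mathcal J(pu))\le a(E_p)\le p\,a(S).$$
Dividing by $p$ and letting $p\to\infty$ proves assertion 1.

The generic Lelong number of $S$ along $Z_i$ is $\inf_{x\in Z_i}\nu(S,x)$. If it is zero, then by Skoda's theorem $\mathcal J(pu)$ does not vanish identically on $Z_i$ for any $p$. Hence $v_i(S)=0$.

If it is positive, then $\mathcal J(pu)$ vanishes on $Z_i$ for large $p$. Proposition 4(a) gives $p\,v_i(S)\ge v_i(\mathcal J(pu))>0$. This proves assertion 3.

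The last statement of the theorem follows from assertions 2 and 3 and linear independence. ∎

## 8. Polynomial automorphisms

**Proof of Corollary B.** Take $X=\mathbb P^k$ and $\omega$ the Fubini–Study form. Then $d_n=\deg f^n$, and $a(S)=\deg S$ for currents on $\mathbb P^k$.

Put $u_\infty=-\frac12\log(1+|z|^2)$, so that $[H_\infty]=\omega+dd^cu_\infty$. The density of $\mu$ on $\mathbb C^k$ is proportional to $e^{2(k+1)u_\infty}$, and the Jacobian $J$ of $f$ is a nonzero constant. Hence
$$(f^n)^*\mu\ge|J|^{2n}e^{2(k+1)u_\infty\circ f^n}\mu .$$
Repeat the proof of (6) with $\Phi_n=L^nh+(k+1)L^nu_\infty$. It yields (6) and (7) with $A_m$ replaced by $(k+1)w_m(H_\infty)$. Since the $v_i$ are nontrivial, it follows that $v_i(H_\infty)>0$ for all $i$.

The usual pullback of $[H_\infty]$ by $f^n$ is $d_n[H_\infty]$. So Theorem A gives
$$[H_\infty]=\Big(1-\sum v_i(H_\infty)\Big)T+\sum v_i(H_\infty)T_i .$$
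Each $T_i$ is therefore supported on $H_\infty$, and so equals $[H_\infty]$. By linear independence, $r\le1$. Take $v=v_1$ if $r=1$, and take $v$ trivial if $r=0$. This proves the convergence.

Now suppose that $f$ is algebraically stable. Then $T=T_+$ does not charge $H_\infty$ [S], so $r=1$. The images $X_n$ of $H_\infty$ under $f^n$ form a decreasing sequence of irreducible varieties, equal to $X^+$ for all $n\ge l$, say. By assertion 3, it remains to show that the center $Z$ of $v$ is $X^+$.

If a hypersurface $D$ contains $X^+$, then $(f^{l*}[D])_X\ge[H_\infty]$. By stability, $(f^{(n+l)*}[D])_X\ge\lambda^n[H_\infty]$. The normalized limit thus charges $H_\infty$, so $v(D)>0$ and $Z\subset D$. Hence $Z\subset X^+$.

Conversely, let $E$ be the divisor defined on a model by the ideal of $Z$. Since $Z\subset H_\infty$ and $f$ is polynomial, $(f^{n*}E)_X$ is a multiple of $H_\infty$. It is nonzero only if $X_n\subset Z$. As $a(E)\ge v(E)>0$, it is nonzero for large $n$. Hence $X^+\subset Z$. ∎

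**Comparison with [CG].** Suppose $f$ has degree at least two and contracts $H_\infty$ to a point outside $I^+$. Then $f$ is algebraically stable, and its top-degree part is a constant vector times a single form. So $I^+$ has codimension two, and the second algebraic degree of $f$ is less than $\lambda^2$. By submultiplicativity, $\lambda_2<\lambda^2$, and Corollary B applies.

**The hypothesis cannot be dropped.** Let $h$ be a quadratic Hénon map of $\mathbb C^2$ with Green function $G$. The map $f=h\times h$ is a regular automorphism of $\mathbb C^4$ with $\lambda_1=2$ and $\lambda_2=4$. For $0<t\le1$, let $S_t$ be the current of degree one with potential $\max(t\log^+|z|,\log^+|w|)$. On $\mathbb C^4$,
$$2^{-n}(f^n)^*S_t\longrightarrow dd^c\max(tG(z),G(w)).$$
On $\{G(z)>0,\ G(w)>0\}$ these limits are nonzero, and they are carried by the pairwise disjoint sets $\{tG(z)=G(w)\}$. They span an infinite-dimensional space, so the conclusion of Theorem A fails for $f$.
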